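# KPZ fluctuations of the multicolour box-ball system with random initial conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The box-ball system with $n$ colours and a carrier of finite capacity is a deterministic, reversible, integrable automaton. We start it from independent uniformly distributed colours. We prove that if first time and then $n$ tend to infinity, the integrated current of one colour converges, in the sense of finite-dimensional distributions, to the stationary KPZ fixed point. In particular, the current has Baik–Rains fluctuations, and the two-point function is described by the Prähofer–Spohn scaling function. The proof shows that carriers of very different capacities generate almost the same large-scale dynamics, uniformly in $n$. This comparison rests on an oscillation theorem for the ultradiscrete Hirota–Miwa equation.

## 1. Introduction

The box-ball system (BBS) of Takahashi and Satsuma [TS] is a soliton automaton. It has versions with a bounded carrier and with several colours of balls, and these are the crystal limits of integrable vertex models [IKT]. Its dynamics from two-sided random configurations were developed by Croydon, Kato, Sasada and Tsujimoto [CKST], using Pitman's transformation, and by Ferrari, Nguyen, Rolla and Wang [FNRW]. Later work has treated hydrodynamics [CS, KMP], tagged solitons [OSS] and the multicolour model [K, KLO]. The current fluctuations found in [CKST] are Gaussian. That paper contrasts them with the non-Gaussian fluctuations of the exclusion process at density one half, and asks whether the BBS has a scaling limit in continuous time.

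These questions belong to a larger puzzle. In simulations, the spin correlations of the Heisenberg chain at infinite temperature follow the scaling function of the Kardar–Parisi–Zhang (KPZ) class, although the dynamics contain no noise [LZP, TTB]. The KPZ exponent is expected in a wide class of integrable systems with non-abelian symmetry [IDG], and microscopic derivations of it have recently appeared (see [T] and its references). Identifying the scaling function is a separate problem, which [T] lists as open. Indeed, some three-state automata numerically show the KPZ exponent with a different function [SKGP]. We know of no deterministic Yang–Baxter integrable chain for which the KPZ function has been derived. In this article we derive it, together with the full space-time law, for the BBS with many colours.

We first define the model. A configuration is a sequence $\eta\in(\mathbb Z/n\mathbb Z)^{\mathbb Z}$ of colours, one of which may be read as an empty box. A carrier holding $b$ balls moves from left to right. At a site of colour $i$, it deposits the first colour in the list $i-1,i-2,\dots,i-n$ that it holds, and picks up $i$. The deposited colours form $T_b\eta$. Throughout, the $\eta_z$ are independent and uniform. Then $T_b$ is almost surely well defined, and is invertible and measure preserving (Lemma 2.1).

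Define the height function $H_b:\mathbb Z\times\mathbb Z_+\to\mathbb Z$ as follows. The value $H_b(0,t)$ is the number of balls of colour $0$ carried from site $0$ to site $1$ in the first $t$ passes, and
$$H_b(z,t)-H_b(z-1,t)=-\mathbf 1\{(T_b^t\eta)_z=0\}.$$
A bar denotes centring, so $\bar H_b(z,t)=H_b(z,t)-(bt-z)/n$. Put
$$V(b)=\frac{b(b+n)}{n+1},\qquad \Gamma(b)=\frac{b(b-1)(b+n)}{n(n+1)(n+2)}.$$
Fix a capacity $\ell\ge2$. For $N\in\mathbb N$, let $\varepsilon=(\Gamma(\ell)N)^{-1/3}$ and
$$\mathfrak h_{n,N}(x,t)=\varepsilon\,\bar H_\ell\Big(\big\lfloor V(\ell)\lfloor tN\rfloor+2nx\varepsilon^{-2}\big\rfloor,\ \lfloor tN\rfloor\Big).$$
The stationary KPZ fixed point [MQR, DOV] is given by $\mathfrak h(x,0)=B(2x)$ and
$$\mathfrak h(x,t)=\sup_y\{B(2y)+\mathcal L(y,0;x,t)\},\qquad t>0,$$
where $B$ is a standard two-sided Brownian motion and $\mathcal L$ is an independent directed landscape.

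**Theorem 1.1.** *For all $(x_1,t_1),\dots,(x_r,t_r)\in\mathbb R\times[0,\infty)$ and every bounded continuous $f:\mathbb R^r\to\mathbb R$,*
$$\lim_{n\to\infty}\limsup_{N\to\infty}\Big|\mathbf Ef\big((\mathfrak h_{n,N}(x_i,t_i))_{i\le r}\big)-\mathbf Ef\big((\mathfrak h(x_i,t_i))_{i\le r}\big)\Big|=0.$$

In particular, the rescaled current along the line $z=V(\ell)t$ converges to $\mathfrak h(0,1)$, which has the Baik–Rains distribution [BR]. For the two-point function, set
$$S(z,t)=\operatorname{Cov}\big(\mathbf 1\{(T_\ell^t\eta)_z=0\},\mathbf 1\{\eta_0=0\}\big).$$
The Prähofer–Spohn function [PS] is $f_{\rm KPZ}=\frac14 g''$, where $g(x)=\operatorname{Var}\mathfrak h(x,1)$.

**Corollary 1.2.** *For every $\varphi\in C_c^1(\mathbb R)$,*
$$\lim_{n\to\infty}\limsup_{N\to\infty}\left|n\sum_zS(z,N)\,\varphi\Big(\frac{z-V(\ell)N}{2n(\Gamma(\ell)N)^{2/3}}\Big)-\int\varphi f_{\rm KPZ}\right|=0.$$

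The order of the limits matters. Time tends to infinity for a fixed finite alphabet, so the same initial randomness is reused indefinitely. Given any accuracy, a single automaton obeys the KPZ law to that accuracy at all large times. We do not claim that the law is exactly KPZ for fixed $n$, and we make no claim about the Heisenberg chain.

The main step is a comparison of different carriers acting on the same configuration. Write $\zeta=0.31$. What matters about this number is that $\frac14<\zeta<\frac13$.

**Theorem 1.3.** *Let $n\ge\max\{600,\ell+1\}$, $b\ge n$ and $\rho=b/n$. Suppose that the integers $t,k\ge0$ and $y$ satisfy*
$$|t\Gamma(\ell)-k\Gamma(b)|\le2\Gamma(b),\qquad |tV(\ell)-kV(b)-y|\le1.$$
*Then, for every $z$,*
$$\mathbf E\big|\bar H_\ell(z,t)-\bar H_b(z-y,k)\big|\le(k+1)^{\zeta}\big(C\rho+C_n\rho^{3\zeta}\big),$$
*where $C$ is an absolute constant and $C_n$ depends only on $n$.*

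The KPZ scale here is $\rho k^{1/3}$. Thus arbitrarily many passes of the small carrier can be replaced, with a small error, by a bounded number of passes of a large one. When $n$ is large, the latter converge to Pitman transformations driven by independent Brownian motions.

**Remark 1.4.** The approach is motivated by the theorem of Dauvergne and Virág [DV2] that the directed landscape in a half-plane is a function of a sequence of independent Brownian motions. Here the other colours play the role of that sequence. Comparing solutions of different slopes is a standard method in last passage percolation [BCS], and Theorem 2.3 below can be viewed as a higher-order version of it.

Section 2 develops the structure of the commuting dynamics and proves the oscillation theorem. Section 3 contains the proof of Theorem 1.3. Section 4 deduces Theorem 1.1 and Corollary 1.2, and Section 5 lists some open questions.

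## 2. Commuting dynamics of the BBS

### 2.1. Carrier processes

Let $\mathcal B_b$ be the set of $n$-periodic sequences of non-negative integers whose sum over a period is $b$. These are the states of a carrier of capacity $b$, and we identify colours with elements of $\mathcal B_1$. Write $x[i,j]=x_i+\dots+x_j$, with empty sums equal to zero. For $a\ge b$, $x\in\mathcal B_a$ and $y\in\mathcal B_b$, define
$$q_m=q_m(x,y)=\max_{j\ge m}\big(y[m,j]-x[m,j-1]\big),\tag{2.1}$$
$$\tilde y_m=y_m+q_{m+1}-q_m,\qquad \tilde x_m=x_m-q_{m+1}+q_m.\tag{2.2}$$
Since $q_m=y_m+(q_{m+1}-x_m)^+$, we have
$$\tilde y_m=\min\{x_m,q_{m+1}\},\qquad y_m=\min\{\tilde x_m,q_m\}.\tag{2.3}$$

The map $\mathsf R(x,y)=(\tilde y,\tilde x)$ is the combinatorial $R$-matrix, a periodic form of Pitman's transformation, and $b-q_0$ is its energy. For $b=1$ it is the carrier rule. We use the following classical facts [NY], [IKT, Section 2.2].

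* The map $\mathsf R:\mathcal B_a\times\mathcal B_b\to\mathcal B_b\times\mathcal B_a$ is a bijection.
* It satisfies the affine Yang–Baxter equation. That is, the two ways of reversing three factors by three adjacent exchanges give the same output. Moreover, for each outer factor, they give the same total energy for the two exchanges involving that factor.

Let $W^b=W^b(\eta)$ be the carrier of capacity $b$ just after site $0$.

**Lemma 2.1.** *(a) The maps $T_b$ are almost surely well defined and invertible. They preserve the law of $\eta$ and commute. For $a>b$,*
$$\mathsf R(W^a\circ T_b,W^b)=(W^b\circ T_a,W^a).$$
*(b) For any capacities $b_1,b_2,\dots$, the carriers $W^{b_1},\ W^{b_2}\circ T_{b_1},\ W^{b_3}\circ T_{b_2}T_{b_1},\dots$ are independent and uniform. They are functions of $(\eta_z)_{z\le0}$.*

*Proof.* After $b$ consecutive sites of colour $i$, the carrier holds only colour $i$. Hence there is almost surely a unique two-sided carrier process, and it is a function of the sites to its left. As $\mathsf R$ is a bijection, the uniform law is stationary for the carrier chain, and the preceding observation shows that it is the only stationary law.

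Applying the bijection along a finite block shows that $T_b\eta$ is i.i.d. uniform, and that $W^b$ is independent of $((T_b\eta)_z)_{z\le0}$. Iterating gives (b), as in the study of the current in [CKST]. The inverse of $T_b$ is given by the same rule with both space and the order of the colours reversed.

Finally, let $y(z)$ be the $b$-carrier of $\eta$ and $x(z)$ the $a$-carrier of $T_b\eta$. The Yang–Baxter equation for $(x(z-1),y(z-1),\eta_z)$ shows that $\tilde x(z)$ and $\tilde y(z)$ obey the carrier recursions in the opposite order, with the same final output. Uniqueness of carriers completes the proof. ∎

Note that $T_1$ is the right shift. We add the colour rotation $T_\infty\eta=\eta-1$. It commutes with every $T_b$, and $W^b_m\circ T_\infty=W^b_{m+1}$. We call $1,2,\dots,\infty$ *directions*. For a finitely supported integer vector $P=\sum P_\alpha e_\alpha$, let $T^P=\prod T_\alpha^{P_\alpha}$. For a function $G$ of $\eta$, write $G(P)=G\circ T^P$ and $\Delta_\alpha G=G\circ T_\alpha-G$. Define $Q_{\alpha\beta}=Q_{\beta\alpha}$ by
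$$Q_{ba}=q_0(W^a\circ T_b,W^b)\quad(b<a<\infty),\qquad Q_{b\infty}=W^b_0.$$
For distinct directions we have
$$\Delta_\alpha Q_{\beta\gamma}=\Delta_\beta Q_{\alpha\gamma}=\Delta_\gamma Q_{\alpha\beta}.\tag{2.4}$$
This is the energy part of the Yang–Baxter equation if all three directions are finite, and it is (2.2) otherwise. Consequently, for each $\gamma$ there is a unique cocycle $F_P(\gamma)$, defined when $P_\gamma=0$, with
$$F_{e_\alpha}(\gamma)=Q_{\alpha\gamma},\qquad F_{P+P'}(\gamma)=F_P(\gamma)+F_{P'}(\gamma)\circ T^P.$$
We call $\gamma$ a *probe*, and write $J_P=F_P(\infty)$. Then
$$H_b(z,t)=J_{te_b-ze_1}.\tag{2.5}$$

For a finite probe $a$, put $\psi_m(P)=-F_{P+me_\infty}(a)$, so that $\psi_m-\psi_{m+1}=W^a_m$. Define $(\mathsf L_y\phi)_m=\max_{j\ge m}(y[m,j]+\phi_j)$. By (2.1),
$$\psi(P)=\mathsf L_{W^b(P)}\psi(P+e_b),\qquad b<a.$$
Iterating gives the last passage formula
$$F_{ke_b}(a)=\max_{0=m_0\le\dots\le m_k}\Big\{\sum_{j=1}^ky^j[m_{j-1},m_j]-x[0,m_k-1]\Big\}.\tag{2.6}$$
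Here $y^j=W^b((j-1)e_b)$ and $x=W^a(ke_b)$ are independent and uniform, by Lemma 2.1(b).

**Lemma 2.2.** *For $\alpha<\beta<\gamma$,*
$$Q_{\alpha\gamma}=\min\{Q_{\alpha\beta},Q_{\beta\gamma}\}.\tag{2.7}$$

*Proof.* For $\gamma=\infty$ this is (2.3). Otherwise, let $y=W^\alpha$ and $x=W^\beta(e_\alpha)$, so that $\tilde y=W^\alpha(e_\beta)$. Splitting the maximum in (2.1) at $j\ge0$ and using (2.2) gives
$$q_0+x[0,j]=\max\Big\{\max_{0\le i\le j}(y[0,i]+x[i,j]),\ q_0+\tilde y[0,j]\Big\}.$$
Take $\psi$ for the probe $\gamma$, add $\psi_j(e_\alpha+e_\beta)$ to both sides, and maximise over $j$. We obtain $\psi_0(e_\alpha)=\max\{\psi_0(0)-Q_{\alpha\beta},\psi_0(e_\beta)\}$, which is (2.7). ∎

### 2.2. The dual probe

We need one further probe, denoted by $*$ and placed after $\infty$ in the order. It corresponds to the dual carriers of [KOY]. Fix a size $a$, an element $g\in\mathcal B_a$ and a corner $P_-\le0$. Choose a sequence $\psi^*(P_-)$ with $\psi^*_m(P_-)-\psi^*_{m+1}(P_-)=g_m$. Extend it to $P\ge P_-$ by
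$$\psi^*(P+e_b)=\mathsf K_{W^b(P)}\psi^*(P),\qquad\psi^*_m(P+e_\infty)=\psi^*_{m+1}(P),$$
where $(\mathsf K_y\phi)_m=\max\{\phi_m-y_m,\phi_{m+1}\}$.

This is consistent. Indeed, $\mathsf K_x\mathsf K_y$ depends only on the numbers $x_m+y_m$ and $\min\{x_m,y_{m+1}\}$. By (2.2) and (2.3), these equal $\tilde y_m+\tilde x_m$ and $\min\{\tilde y_m,\tilde x_{m+1}\}$ respectively. Put
$$g_m(P)=\psi^*_m(P)-\psi^*_{m+1}(P),\qquad Q_{\alpha*}(P)=\psi^*_0(P)-\psi^*_0(P+e_\alpha),$$
$$F_P(*)=\psi^*_0(0)-\psi^*_0(P).$$
Then $Q_{\infty*}=g_0$ and $Q_{b*}=\min\{W^b_0,g_0\}$. Hence (2.7) also holds for $\gamma=*$.

We always take $g$ uniform and independent of $\eta$. With $p_m=\min\{w_m,g_m\}$, consider the map
$$(w_m,g_m)_m\mapsto(w_m-p_m+p_{m+1},\ g_m-p_m+p_{m+1})_m.$$
It is a bijection of $\mathcal B_b\times\mathcal B_a$, because the minimum of the two outputs at $m$ is $p_{m+1}$. Its second component is the update of $g$. By Lemma 2.1(b) and induction, $g(P)$ is therefore uniform, and independent of the carriers along any increasing lattice path starting at $P$.

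### 2.3. The oscillation theorem

**Theorem 2.3.** *Let $b_1<\dots<b_d<\gamma_1<\dots<\gamma_{d+2}$, where $\gamma_{d+2}=*$ is allowed. Let $P$ be supported on $b_1,\dots,b_d$, with $P\ge P_-$ if $*$ is used. Almost surely, there is no real $c$ for which the numbers $F_P(\gamma_j)-c$ are non-zero and alternate in sign.*

The bound does not depend on the size of $P$. We use the following theorem of Speyer and Williams [SW, Section 3]. Suppose that a real function $p$ on the $k$-subsets of a finite ordered set satisfies
$$p(Sik')+p(Sjl)=\min\{p(Sij)+p(Sk'l),\ p(Sil)+p(Sjk')\}\tag{2.8}$$
whenever $|S|=k-2$ and $i<j<k'<l$ lie outside $S$. Then there is a finite bipartite graph $G$ in a disc, with real edge weights and with the ordered set as black boundary vertices, such that $p(S)$ is, up to a common constant, the minimal weight of a perfect matching of $G\setminus S$. (In [SW] this is stated for disjoint paths in a planar network. Splitting each internal vertex into an incoming and an outgoing vertex, and attaching a pendant vertex to each sink, gives the form above.)

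*Proof of Theorem 2.3.* We may assume that $P\ne0$.

**Step 1: a tau function.** The relation obtained in this step is the ultradiscrete Hirota–Miwa equation, whose link with the BBS is well known [HHI]. Work on the orthant $R\ge P\wedge0$ in the listed directions other than $*$. There is a function $\tau$ with $\Delta_\alpha\Delta_\beta\tau=Q_{\alpha\beta}$ for $\alpha\neq\beta$. To construct it, set $\tau=0$ on the axes of the orthant and proceed by induction; (2.4) makes the induction consistent. If $*$ is used, put $\tau(R+e_*)=\tau(R)+F_R(*)$. For each probe,
$$F_P(\gamma)=\tau(P+e_\gamma)-\tau(e_\gamma)-\tau(P)+\tau(0).$$

Adjoin a smallest direction $0$, with $e_0=0$ and $Q_{0\beta}=0$. Then (2.7) remains true. Writing $\tau_{\alpha\beta}=\tau(R+e_\alpha+e_\beta)$, we claim that
$$\tau_{\alpha\gamma}+\tau_{\beta\delta}=\min\{\tau_{\alpha\beta}+\tau_{\gamma\delta},\ \tau_{\alpha\delta}+\tau_{\beta\gamma}\},\qquad\alpha<\beta<\gamma<\delta,\tag{2.9}$$
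whenever all terms are defined. If $R_*=0$, then by (2.7) this reduces to the identity
$$x\wedge y+y\wedge z=\min\{x+z,\ (x\wedge y\wedge z)+y\}$$
for $(x,y,z)=(Q_{\alpha\beta},Q_{\beta\gamma},Q_{\gamma\delta})$.

If $R=R'+e_*$, number $\alpha,\beta,\gamma,\delta,*$ as $1,\dots,5$. Let $[ij]$ be the value of $\tau$ at $R'$ plus the three unit vectors other than those numbered $i,j$. The case already proved, applied at $R'+e_\delta$, $R'+e_\alpha$ and $R'+e_\gamma$ in turn, gives
$$\begin{aligned}[13]+[25]+[24]&=\min\{[12]+[35]+[24],\ [15]+[23]+[24]\}\\&=\min\{[12]+[23]+[45],\ [12]+[25]+[34],\ [15]+[23]+[24]\}\\&=\min\{[12]+[34],\ [14]+[23]\}+[25].\end{aligned}$$
This is (2.9) at $R$.

**Step 2: a planar graph.** Set $P_0=-\sum_jP_{b_j}$. Form an ordered set consisting of $|P_\alpha|$ consecutive copies of each $\alpha\in\{0,b_1,\dots,b_d\}$, followed by one copy of each $\gamma_j$. If a subset $S$ contains $s_\alpha$ copies of $\alpha$, define
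$$p(S)=\tau\Big(P\wedge0+\sum_\alpha s_\alpha e_\alpha\Big)+\Lambda\sum_\alpha\binom{s_\alpha}2.$$
For large $\Lambda$, this satisfies (2.8). For four different directions, the relation is (2.9). If three directions coincide, the three sums in (2.8) are equal. In the remaining cases, the left side equals one sum on the right, and the other sum carries an extra penalty of at least $\Lambda$.

Let $I_+$ and $I_-$ consist of the copies with $P_\alpha>0$ and $P_\alpha<0$ respectively. They have equal size. Moreover, $F_P(\gamma)$ equals $p(I_+\cup\{\gamma\})-p(I_-\cup\{\gamma\})$ up to a constant independent of $\gamma$. Take the graph $G$ for subsets of size $|I_+|+1$.

For a black vertex $z$, let $\phi_\pm(z)$ be the minimal weight of a perfect matching of $G\setminus(I_\pm\cup\{z\})$. This is $+\infty$ if there is no such matching or if $z\in I_\pm$. For a white vertex $w$, let
$$\phi_\pm(w)=\min_{z\sim w}\{\phi_\pm(z)+\operatorname{wt}(wz)\}.$$
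If $wy$ belongs to an optimal matching $M$ for some $\phi_\pm(z)$, then
$$\phi_\pm(w)=\phi_\pm(y)+\operatorname{wt}(wy).\tag{2.10}$$
To see this, take $y'\sim w$ with $\phi_\pm(y')<\infty$, and an optimal matching $M'$ for $y'$. The multigraph $M+M'+wy'-wy$ has degree one at $z$ and $y$, and degree two elsewhere in $G\setminus I_\pm$. It therefore splits into two matchings, missing $z$ and $y$ respectively. Comparing weights gives $\phi_\pm(y)+\operatorname{wt}(wy)\le\phi_\pm(y')+\operatorname{wt}(wy')$, as required.

**Step 3: a maximum principle.** Suppose the theorem fails. After adding a constant to $\phi_+$, the vertices $\gamma_j$ lie alternately in the disjoint sets
$$\Omega_+=\{\phi_+<\phi_-\},\qquad\Omega_-=\{\phi_-<\phi_+\}.$$
Let $\gamma_j\in\Omega_+$. Choose an optimal matching $M_+$ for $\phi_+(\gamma_j)$, and an optimal matching $M_-$ for $\phi_-(i)$, where $i\in I_+$. The alternating path that leaves $\gamma_j$ along $M_-$ ends in $I_-$.

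This path stays in $\Omega_+$. Along an $M_-$ edge from black to white, (2.10) shows that $\phi_-$ increases by the edge weight, while $\phi_+$ increases by at most that amount. Along an $M_+$ edge from white to black, $\phi_+$ decreases by the edge weight, while $\phi_-$ decreases by at most that amount.

In the same way, each $\gamma_j\in\Omega_-$ is joined to $I_+$ inside $\Omega_-$. Paths from consecutive probes are disjoint, so by planarity their endpoints occur in reverse order along the boundary. This produces $d+2$ ordered elements lying alternately in $I_+$ and $I_-$. But $I_+\cup I_-$ consists of at most $d+1$ blocks, each contained in one of the two sets, which is a contradiction. ∎

## 3. Random initial configurations

### 3.1. Mean values

Let $h_b=|\mathcal B_b|=\binom{b+n-1}{n-1}$. For $m\ge1$, define
$$\mu_m(b)=\frac{(b+n)\,b(b-1)\cdots(b-m+1)}{n(n+1)\cdots(n+m)},\qquad u_m(a)=\prod_{j=1}^m\frac{n-j}{a+j},$$
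and set $\mu_m(P)=\sum_bP_b\,\mu_m(b)$. Thus $V=n\mu_1$ and $\Gamma=\mu_2$. Formulas for mean energies in terms of Schur functions go back to [KLO, KMP]. We need the following form.

**Lemma 3.1.** *If $P$ is supported on capacities smaller than $a$, then*
$$\mathbf EF_P(a)-\mathbf EJ_P=\sum_{m=1}^{n-1}\mu_m(P)u_m(a).$$
*For the dual probe of size $a$, the same holds with $u_m(-a-n)$ in place of $u_m(a)$. If $\rho\ge1$, $b\le\rho n$ and $a\ge2\rho n$, then $\|Q_{ba}\|_p\le C_p\,\rho$.*

*Proof.* It suffices to consider $P=e_b$. By (2.1), $a+q_0(x,y)$ is the first row of the RSK shape of the $2\times n$ matrix with rows $y,x$. The number of pairs with shape $(\lambda_1,\lambda_2)$, where $\lambda_1\ge a$, is $h_{\lambda_1}h_{\lambda_2}-h_{\lambda_1+1}h_{\lambda_2-1}$. Summing gives
$$\mathbf P(Q_{ba}\ge r)=\frac{h_{b-r}}{h_b}\,\frac{h_{a+r}}{h_a},\qquad0\le r\le b.$$
Now use the identities
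$$\frac{h_{a+r}}{h_a}=\prod_{j=1}^{n-1}\frac{a+r+j}{a+j}=1+\sum_{m=1}^{n-1}\binom rm u_m(a),\qquad\sum_{r=0}^b\binom rm h_{b-r}=\binom{b+n}{n+m}.$$
Summation over $r$ yields the first claim. For the dual probe, $\mathbf P(Q_{b*}\ge r)=h_{b-r}h_{a-r}/(h_bh_a)$, and $h_{a-r}/h_a$ is the same product evaluated at $-a-n$.

Finally, with $s=(n-1)/(\rho n)$, successive tail probabilities of $Q_{ba}$ have ratio at most $(1+s/2)/(1+s)\le1-1/(8\rho)$. ∎

### 3.2. Concentration

The next bounds are crude, but uniform in $n$.

**Lemma 3.2.** *Let $\rho\ge1$ with $\rho n\in\mathbb N$. Let $b\le\rho n$ and $a\ge4\rho n$, and put $v=\rho n/a$. For $k\ge1$, $p\ge2$ and $0<\delta\le\frac16$,*
$$\|\bar J_{ke_b}\|_p\le C\rho\sqrt k,\qquad\|\bar F_{ke_b}(a)\|_p\le C\rho\,k^\delta\big(k/v+v^{-2}\big)^{1/2}.$$
*For the dual probe of size $a$, the centred increment along any segment $ke_b$ has $L^p$ norm at most $C\rho k^{1/2+\delta}/v$. Here $C=C(p,\delta)$.*

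*Moreover, if $m^*$ is the largest value of $m_k$ among the maximisers in (2.6), then*
$$\mathbf Em^*\le C+C\frac na\Big(\mathbf EF_{ke_b}(\lfloor a/2\rfloor)-\mathbf EF_{ke_b}(a)\Big).\tag{3.1}$$

*Proof.* We use three elementary facts. First, for $x$ uniform on any $\mathcal B_a$,
$$\big\|x[0,m-1]-ma/n\big\|_p\le C_p\sqrt m\,(1+a/n).\tag{3.2}$$
Indeed, for $0<m<n$ the sum is binomial with $a$ trials and a $\mathrm{Beta}(m,n-m)$ success probability, and the centred sum is periodic in $m$. Second, if variables $X_m$ have uniformly bounded moments of every order, then so does $\sup_{m\geq 0}|X_m|/(1+m)^\delta$. Third, let $Z$ be a function of independent variables, and let $Z^{(j)}$ be obtained by resampling the $j$th. Burkholder's inequality and symmetry give
$$\|\bar Z\|_p^2\le C_p\sum_j\|(Z-Z^{(j)})^+\|_p^2.\tag{3.3}$$

The bound for $J$ follows from Lemma 2.1(b) and (3.2).

Let $Z$ be the maximum in (2.6). Define $Z'$ using the same $y^j$ and an independent uniform $x'\in\mathcal B_{\lfloor a/2\rfloor}$. Evaluating $Z'$ on the maximiser of $Z$ gives
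$$Z'-Z\ge(x-x')[0,m^*-1]\ge\frac an\Big(\frac{m^*}2-Y(1+m^*)^{2/3}\Big),$$
where $Y$ has bounded moments. Hence $m^*\le4(n/a)(Z'-Z)+C(1+Y)^3$, which proves (3.1). Since $Z\ge0$ and $\|Z'\|_p\le Ck\rho$, it also gives $\|m^*\|_p\le C(1+kv)$.

By (3.2), resampling $x$ lowers $Z$ by at most $C(\rho/v)(1+kv)^{1/2+\delta}$ in $L^p$. If $y^j$ is resampled, follow the old maximiser through column $j-1$, remain at its level $m\le m^*$ in column $j$, and continue optimally. The loss is at most $Q_{ba}((j-1)e_b+me_\infty)$. The maximum of this over $m\le m^*$ has $L^p$ norm at most $C\rho k^\delta$. Now (3.3) gives the bound for $F$.

The dual increment involves only the levels $0,\dots,k$. Resampling one carrier changes it by at most the largest change in those coordinates, which is $O(\rho k^\delta)$ in $L^p$. Resampling $g$ changes it by at most the largest change in its partial sums, which is $O(k^{1/2+\delta}a/n)$. Apply (3.3) again. ∎

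### 3.3. Combinations of dynamics with small current

Define $[\![P]\!]=\mathbf E|\bar J_P|$. By stationarity, this is symmetric and subadditive in $P$. From now on, $d=300$ and $n\ge2d$.

Call capacities $b_1<\dots<b_d$ *$\omega$-separated* if $\rho:=b_d/n\ge1$ and $b_j-b_{j-1}\ge\omega b_d$ for every $j$, where $b_0=0$. Put $\nu_m(P)=\rho^{-m-1}\mu_m(P)$. Then $|\nu_m(e_{b_j})|\le2$ for all $m$. For $r\le d$, the Vandermonde formula gives
$$\det\big(\nu_m(e_{b_j})\big)_{m,j\le r}=\frac{\prod_{j\le r}b_j(b_j+n)\prod_{i<j\le r}(b_j-b_i)}{\prod_{m\le r}\rho^{m+1}n(n+1)\cdots(n+m)}\ge c(\omega)>0.\tag{3.4}$$
So these matrices have bounded inverses.

A vector with coordinates of order $M$ trivially has $[\![P]\!]=O(\rho M^{1/2})$. The next result improves the exponent to one below $\frac13$ when the low moments are small.

**Proposition 3.3.** *Let $P$ be supported on $\omega$-separated capacities, and let $M\ge1$. If $|\nu_m(P)|\le M^{1/2}$ for $m<d$ and $|\nu_d(P)|\le M$, then $[\![P]\!]\le C(\omega)\rho M^\zeta$.*

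*Proof.* Constants may depend on $\omega$. Put $L=M^{1/(2d)}$, so that $M^\zeta=L^{3d/5+6}$. We may assume that $L$ is large, since otherwise $P$ is bounded by (3.4). Call an event *overwhelming* if its complement has probability $O(L^{-p})$ for every $p$.

Write $\Phi_R(0)=J_R$. For $v>0$, let $\Phi_R(v)=F_R(\lceil\rho n/v\rceil)$. For $v<0$, let $\Phi_R(v)=F_R(*)$, with a dual probe of size $\lceil\rho n/|v|\rceil$ whose corner lies below all the vectors considered. By Lemma 3.1,
$$\mathbf E[\Phi_R(v)-\Phi_R(0)]=\rho\sum_{m=1}^{n-1}\nu_m(R)\,\hat u_m(v),\tag{3.5}$$
where $|\hat u_m(v)|\le|v|^m$ for every $m$. For $m\le d$ and small $v$, we also have
$$\hat u_m(v)=c_mv^m(1+O(|v|)),\qquad c_m=\prod_{j\le m}(1-j/n)\in[2^{-d},1].$$

**Step 1: a vector with an oscillating mean.** Let
$$\pi(s)=s^2\prod_{j=1}^{d-2}(2j-s)=\sum_m\pi_ms^m,\qquad s_j=2j-1\quad(1\le j<d).$$
Then $\pi(s_j)$ has sign $(-1)^{j-1}$. Fix $\sigma>0$ with $\sigma s_j<|\pi(s_j)|$ for all these $j$. Then fix $s_0\in(0,1)$ with $|\pi(\pm s_0)|<\sigma s_0$.

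Put $A=L^{d+4}$. By (3.4), there is an integer vector $P^\circ$ on the given capacities with
$$c_m\nu_m(P^\circ)=A\pi_mL^m+O(1),\qquad m\le d.$$
It suffices to bound $[\![R]\!]$ for $R=P^\circ$ and for $R=P^\circ+P$. Fix either choice. Let
$$Y=\Big\lfloor\frac{\sigma AL}{c_1\nu_1(e_{b_d})}\Big\rfloor\asymp L^{d+5},\qquad R_y=R+ye_{b_d}\quad(|y|\le Y).$$
The coordinates of $R_y$ are $O(L^{2d+4})$. For fixed $s$, equation (3.5) gives
$$\mathbf E[\Phi_{R_y}(s/L)-\Phi_{R_y}(0)]=\rho A\big(\pi(s)+\sigma sy/Y+O(1/L)\big).$$
By Lemma 3.2 and a union bound, the deviations from these means are overwhelmingly at most $\rho L^{d+7/2}=o(\rho A)$, simultaneously in $y$. Thus, overwhelmingly, the difference $\Phi_{R_y}(s/L)-\Phi_{R_y}(0)$:

* has sign $(-1)^{j-1}$ at $s=s_j$, for $1\le j<d$ and all $|y|\le Y$;
* is negative at $s=s_0$ when $y=-Y$;
* is negative at $s=-s_0$ when $y=Y$.

**Step 2: control near $v=0$.** Let $\kappa=L^{-d/5}$ and
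$$X_i(y)=\Phi_{R_y}(i\kappa)-\Phi_{R_y}(0),\qquad i=1,2.$$
On the event of Step 1,
$$X_2(-Y)\le0\le X_2(Y),\qquad\text{and}\qquad X_2(y)\le0\ \Longrightarrow\ X_1(y)\le0.\tag{3.6}$$
Indeed, all the quantities are integers, so a failure would produce three probes with signs $-,+,-$ relative to a level $c$, as follows.

| Failure | Values of $v$ | Level $c$ |
|---|---|---|
| $X_2(-Y)>0$ | $0,\ 2\kappa,\ s_0/L$ | $\Phi_{R_{-Y}}(0)+\frac12$ |
| $X_2(Y)<0$ | $-s_0/L,\ 0,\ 2\kappa$ | $\Phi_{R_Y}(0)-\frac12$ |
| $X_2(y)\le0<X_1(y)$ | $0,\ \kappa,\ 2\kappa$ | $\Phi_{R_y}(0)+\frac12$ |

Appending $s_1/L,\dots,s_{d-1}/L$ gives $d+2$ ordered probes with alternating signs, contrary to Theorem 2.3.

By (3.5), $X_i(y)-X_i(0)$ has mean $y\sigma_i$, where
$$\sigma_i=\rho c_1\nu_1(e_{b_d})\,i\kappa\,(1+O(\kappa)).$$
By the cocycle property and Lemma 3.2, overwhelmingly
$$|X_i(y)-X_i(0)-y\sigma_i|\le D:=\rho L^{3d/5+3}\qquad\text{for all }|y|\le Y.$$
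Let $y^*$ be the largest $y\in[-Y,Y]$ with $X_2(y)\le0$. By (3.6),
$$X_1(0)+y^*\sigma_1\le D,\qquad X_2(0)+(y^*+1)\sigma_2\ge-D.$$
Put $\lambda=\sigma_1/\sigma_2=\frac12+O(\kappa)$. It follows that, overwhelmingly,
$$\Xi:=\lambda X_2(0)-X_1(0)\ge-3D.$$

On the other hand, the linear terms of (3.5) cancel in $\mathbf E\Xi$, leaving
$$|\mathbf E\Xi|\le C\rho AL^2\kappa^2=C\rho M^\zeta.$$
Since $\|\Xi\|_2\le\rho L^C$, the exceptional event is negligible. Therefore
$$\mathbf E|\Xi|=\mathbf E\Xi+2\mathbf E\Xi^-\le C\rho M^\zeta.\tag{3.7}$$

**Step 3: averaging over colours.** We have
$$(1-\lambda)J_R=\Xi+\Phi_R(\kappa)-\lambda\Phi_R(2\kappa).$$
For a finite probe $a$, the cocycle property gives
$$F_R(a)\circ T_\infty^m-F_R(a)=W^a[0,m-1]\circ T^R-W^a[0,m-1].$$
Let $r=\min\{n,\lceil L^{4d/5}\rceil\}$. By (3.2) and (3.7), for $0\le m<r$,
$$\mathbf E|J_R\circ T_\infty^m-J_R|\le C\rho\big(M^\zeta+\sqrt r/\kappa\big)\le C\rho M^\zeta.$$

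It remains to bound the average $r^{-1}\sum_{m<r}\bar J_R\circ T_\infty^m$. If $r=n$, it vanishes, because each carrier holds a fixed number of balls. Otherwise, split $R$ into its $d$ coordinate segments. Along each, the average is a sum of independent centred variables of variance at most $C\rho^2/r$, by Lemma 2.1(b) and (3.2). Its $L^2$ norm is therefore at most $C\rho L^{d+2}r^{-1/2}\le C\rho M^\zeta$. ∎

### 3.4. Proof of Theorem 1.3

By (2.5) and stationarity, we must bound $[\![P-ke_b]\!]$, where $P=te_\ell-ye_1$. We move $P$ to larger capacities, one capacity at a time.

Let $a_1<a_2<\cdots$ list the numbers $1$ and $\ell$, followed by all integers $\lfloor2^jb\rfloor\ge n$ with $j\in\mathbb Z$. Put $\rho_i=a_{i+d-1}/n$. The capacities $a_i,\dots,a_{i+d-1}$ are $\omega$-separated, where $\omega$ is absolute for $i\ge3$ and depends only on $n$ for $i=1,2$.

For any vector $R$, take the real vector supported on $a_i,\dots,a_{i+d-2}$ that has the same $\mu_1,\dots,\mu_{d-1}$ as $R$. Let $R^i$ be its rounding to an integer vector. By (3.4), the coordinates of $R^i$ and $R^{i+1}$ are $O(M_i(R))$, where
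$$M_i(R)=1+\sum_{m<d}|\mu_m(R)|\,\rho_i^{-m-1}.$$
Also $\mu_m(R^i-R^{i+1})=O(\rho_i^{m+1})$ for $m<d$. Proposition 3.3 therefore gives
$$[\![R^i-R^{i+1}]\!]\le C\rho_iM_i(R)^\zeta,\tag{3.8}$$
with $C$ replaced by $C_n$ when $i\le2$.

Let $a_{i_0}=b$, so that $\rho_{i_0}\asymp\rho$. The hypotheses imply
$$|\mu_1(P)|\le C(k+1)\rho^2,\qquad 0\le\mu_m(P)\le\mu_2(P)\le C(k+1)\rho^3\quad(m\ge2).$$
Thus $M_i(P)\le C(k+1)(\rho/\rho_i)^3$ for $i\le i_0$. Since $P^1=P$ and $3\zeta<1$, summing (3.8) gives
$$[\![P-P^{i_0}]\!]\le(k+1)^\zeta\big(C\rho+C_n\rho^{3\zeta}\big).$$

Now let $R=P^{i_0}-ke_b$, so that $R^{i_0}=R$. The hypotheses give $\mu_m(R)=O(\rho^{m+1})$ for $m=1,2$, and $\mu_m(R)=O((k+1)\rho^{m+1})$ for $3\le m<d$. Hence
$$M_i(R)\le C+C(k+1)(\rho/\rho_i)^4,\qquad i\ge i_0.$$
Choose $i_1\ge i_0$ with $\rho_{i_1}\asymp\rho(k+1)^{1/4}$. Since $4\zeta>1$, summing (3.8) gives $[\![R-R^{i_1}]\!]\le C\rho(k+1)^\zeta$. Finally, $R^{i_1}$ has bounded coordinates, so $[\![R^{i_1}]\!]\le C\rho(k+1)^{1/4}$. Adding the three estimates completes the proof. ∎

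## 4. BBS on $\mathbb R$ and the KPZ fixed point

### 4.1. Large carriers and Brownian queues

Fix $\theta>0$, and let $B,B_1,B_2,\dots$ be independent standard two-sided Brownian motions. Define $G_0=B$ and
$$G_k(s)=\sup_{r\le s}\{G_{k-1}(r)+B_k(s)-B_k(r)-\theta(s-r)\}.$$
We use the Brownian Burke theorem [HW, OY], which is the invariance of drifted Brownian motion under Pitman's transformation, in two forms.

First, for each $s_0$, the variables $G_k(s_0)-G_{k-1}(s_0)$, $k\geq1$, are independent and exponential with rate $\theta$.

Second, let $A$ and $U$ be independent Brownian motions started from zero at $s_0$, with unit variance and drifts $0$ and $\theta$. Let $\xi$ be an independent exponential variable with rate $\theta$, and put
$$U'(s)=A(s)+\Big(\sup_{s_0\le r\le s}\{U(r)-A(r)\}-\xi\Big)^+,\qquad A'=A+U-U'.\tag{4.1}$$
Then $(A',U')$ has the same law as $(A,U)$.

**Proposition 4.1.** *Let $n\to\infty$ and $\varepsilon\to0$. Put $b=\lfloor n/(\theta\varepsilon)\rfloor$ and $z(s)=\lfloor sn\varepsilon^{-2}\rfloor$. Then*
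$$\varepsilon\bar H_b(z(s),k)\ \longrightarrow\ G_k(s)-k/\theta$$
*in distribution, locally uniformly in $s$ and jointly over finitely many $k$.*

*Proof.* Fix $s_0<0<s_1$. For $j,m\ge0$, define the following quantities for the configuration $T_b^j\eta$.

* $\xi^j_m$ is $\varepsilon$ times the number of balls of colour $m$ in its carrier after site $z(s_0)$.
* $A^j_m(s)$ is $\varepsilon$ times the sum of $\mathbf 1\{(T_b^j\eta)_z=m\}-1/n$ over $z(s_0)<z\le z(s)$.
* $U^j_m(s)$ is the same expression with the indicator replaced by the value of $q_m$ at site $z$.

By (2.2),
$$A^{j+1}_m=A^j_m+U^j_{m+1}-U^j_m,\tag{4.2}$$
$$\varepsilon\bar H_b(z(s),k)=A^0_0(0)-A^0_0(s)+\sum_{j<k}\Big(\xi^j_0+U^j_0(s)-U^j_1(s)-\frac{\varepsilon b}n\Big).\tag{4.3}$$

The $A^0_m$ converge to independent standard Brownian motions. The $\xi^j_m$ converge to independent exponential variables with rate $\theta$, independent of these motions. This follows from the invariance principle, Lemma 2.1(b), and the formula $\mathbf P(W^b_m\ge r_m\text{ for }0\le m<l)=h_{b-\sum r_m}/h_b$.

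Apply (2.6) with step capacity $1$ and probe $b$. It expresses $U^j_m(s)$ as a maximum over paths. Restricting to paths that rise by at most $r<n$ levels gives
$$U^{j,r}_m(s)=\max_{m\le i\le m+r}\Big\{\sup_{s_0=t_{i+1}\le\dots\le t_m=s}\ \sum_{l=m}^i\big(A^j_l(t_l)-A^j_l(t_{l+1})\big)-\xi^j[m,i-1]\Big\}.\tag{4.4}$$
This is a continuous function of finitely many inputs. If a maximiser for $s_1$ rises by at most $r$ levels, then so does some maximiser for every $s\le s_1$, by exchanging the tails of crossing paths. Markov's inequality, (3.1) with $\rho=1$, and Lemma 3.1 now give
$$\mathbf P\big(U^j_m\ne U^{j,r}_m\text{ somewhere on }[s_0,s_1]\big)\le\frac Cr\Big(1+\frac{n(z(s_1)-z(s_0))}{b^2}\Big)\le\frac{C(\theta,s_0,s_1)}r.$$
By induction on $j$, all the processes converge jointly. Their limits, which we denote by the same letters, satisfy (4.2), and $U^j_m$ is given by (4.4) with $r=\infty$.

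We now identify the limit. On a bounded interval, Brownian last passage values across $i$ lines are $o(i)$, whereas $\xi^0[m,i-1]\sim i/\theta$. Start from an independent Brownian motion with drift $\theta$ at level $r+1$, and apply (4.1) at levels $r,r-1,\dots,1$, using $A^0_m$ and $\xi^0_m$. The preceding estimates show that the resulting processes converge to the $U^0_m$ as $r\to\infty$.

By the Burke theorem, $U^0_1,A^1_1,A^1_2,\dots$ are therefore independent Brownian motions with drifts $\theta,0,0,\dots$. Iterating, the $U^j_1$, $j\ge0$, are independent Brownian motions with drift $\theta$. They depend only on the levels $m\ge1$, so they are independent of $A^0_0$ and of the $\xi^j_0$.

At level $0$, the pair $(A^{j+1}_0,U^j_0)$ is obtained from $(A^j_0,U^j_1,\xi^j_0)$ by (4.1). The increments of $-G_j$ from $s_0$ satisfy the same recursion, driven by the increments of $\theta s-B_{j+1}(s)$ and by $G_{j+1}(s_0)-G_j(s_0)$. The two sets of inputs have the same law, so (4.3) gives the result. ∎

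**Lemma 4.2.** *Put $k=\lfloor t\theta^3\rfloor$ and $\mathfrak h_\theta(x,t)=G_k(k\theta^{-2}+2x)-k/\theta$. As $\theta\to\infty$ with $\theta^3\in\mathbb N$, the finite-dimensional distributions of $\mathfrak h_\theta$ converge to those of $\mathfrak h$.*

*Proof.* At $t=0$ the two processes agree. For $t>0$,
$$\mathfrak h_\theta(x,t)=\sup_y\{B(2y)+\mathcal L_\theta(y;x,t)\}.$$
Here $\mathcal L_\theta$ is the last passage value across $B_1,\dots,B_k$ from $2y$ to $k\theta^{-2}+2x$, minus $2k/\theta+2\theta(x-y)$. By [DOV, Theorem 1.5] and Brownian scaling, $\mathcal L_\theta$ converges locally uniformly in distribution to $\mathcal L(y,0;x,t)$. It remains to show that the maximiser is tight for fixed $(x,t)$.

As a function of the length $s=k\theta^{-2}+2(x-y)$, the passage value is distributed as the top line of $k$ non-intersecting Brownian motions. By [DV1, Proposition 4.3], it is bounded, simultaneously for all $s>0$, by
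$$2\sqrt{ks}+\sqrt s\,k^{-1/6}\Big(X+C\log^{2/3}\big(1+k^{1/3}|\log(s\theta^2/k)|\big)\Big),$$
where $X\ge0$ is tight uniformly in $k$. Consequently
$$\mathcal L_\theta(y;x,t)\le-c\min\{y^2,\theta|y|\}+C\big(X+\log(2+|y|)\big)(1+|y|)^{1/2}.$$
Since $B(2y)=o(|y|)$, the maximiser is tight. ∎

### 4.2. Proof of Theorem 1.1

It suffices to prove convergence along every sequence with $n\to\infty$ and with $N$ so large that $(1+C_n)\varepsilon^{1-3\zeta}\to0$. Fix $\theta$ and take $b=\lfloor n/(\theta\varepsilon)\rfloor$. Then
$$\Gamma(b)\sim(\theta\varepsilon)^{-3},\qquad V(b)\sim n(\theta\varepsilon)^{-2},\qquad\frac{\lfloor tN\rfloor\Gamma(\ell)}{\Gamma(b)}\to t\theta^3.$$
So Theorem 1.3 eventually applies at time $\lfloor tN\rfloor$, with
$$k=\lfloor t\theta^3\rfloor,\qquad y=\big\lfloor\lfloor tN\rfloor V(\ell)-kV(b)\big\rfloor.$$
If $z$ is the site in the definition of $\mathfrak h_{n,N}(x,t)$, then $(z-y)\varepsilon^2/n\to k\theta^{-2}+2x$, and
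$$\limsup\mathbf E\big|\mathfrak h_{n,N}(x,t)-\varepsilon\bar H_b(z-y,k)\big|\le C(t\theta^3+1)^\zeta/\theta.$$
By Proposition 4.1, $\varepsilon\bar H_b(z-y,k)$ converges to $\mathfrak h_\theta(x,t)$, jointly over the given points. As $\theta\to\infty$, the error tends to zero because $3\zeta<1$. Lemma 4.2 completes the proof. ∎

### 4.3. Proof of Corollary 1.2

At any fixed time, the increments of $\mathfrak h_{n,N}$ are normalised sums of independent variables, with bounded fourth moments. So Theorem 1.1 implies that the covariance of the increment over $[x_1,x_2]$ at time $1$ with the increment over $[x_3,x_4]$ at time $0$ converges to
$$\frac12\int_{x_1}^{x_2}\!\!\int_{x_3}^{x_4}g''(x-x')\,dx'\,dx=2\int\varphi f_{\rm KPZ},\qquad\varphi(x)=\big|[x_1,x_2]\cap(x+[x_3,x_4])\big|.$$
Before the limit, this covariance is twice the weighted sum in the corollary, up to rounding of the endpoints.

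The Fourier transform of $nS(\cdot,N)$ has modulus at most one, by the Cauchy–Schwarz inequality and the independence of the sites at each time. The Fourier transform of the sampled function $\varphi$ has $L^1$ norm at most $C\|\varphi\|_{H^1}$. Hence the sums in the corollary are uniformly bounded functionals on $H^1(\mathbb R)$. This makes the rounding negligible. The trapezoidal functions above span a dense subspace of $H^1(\mathbb R)$, so the result follows. ∎

## 5. Open questions

1. Does the long-time law differ from the KPZ law for every fixed $n$? If so, at what rate does the difference vanish as $n\to\infty$?
2. Can convergence be proved from deterministic initial profiles for one colour, giving Tracy–Widom fluctuations?
3. Does Theorem 1.1 have an analogue for the infinite-capacity model of [K], with equally likely ball colours and a larger density of empty boxes?
4. Theorem 2.3 relies on total positivity. Is there a version for the geometric lifts of the BBS, or a substitute for it in isotropic spin chains?
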